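# A proof of the Graham–Sloane harmonious labelling conjecture for large $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, when $n$ is large, the vertices of any $n$-vertex tree can be labelled bijectively by $\mathbb Z_n$ so that the sums along the edges are distinct. Consequently every sufficiently large tree is harmonious, as conjectured by Graham and Sloane in 1980. The conjecture had been proved asymptotically by Montgomery, Pokrovskiy and Sudakov, and for large trees of bounded degree by Müyesser and Pokrovskiy. We also show that the sum $0$ can be avoided, as proposed by Chang, Hsu and Rogers, unless $n$ is even and two vertices have degree $n/2-O(1)$. An exception of this kind is necessary.

## 1 Introduction

A subgraph of an edge-coloured graph is *rainbow* if its edges have different colours. Many problems on designs, decompositions and labellings ask for a rainbow subgraph which uses nearly every colour, and several of them have recently been solved for large $n$. Montgomery, Pokrovskiy and Sudakov [17] proved Ringel's conjecture, and Montgomery [15] found a transversal with $n-1$ cells in every large Latin square of order $n$. Bowtell, Montgomery, Müyesser and Pokrovskiy [3] proved Andersen's conjecture [1] that a properly coloured $K_n$ has a rainbow path on $n-1$ vertices.

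Here we pass from paths to arbitrary spanning trees. Let $K_{\mathbb Z_n}$ be the complete graph on $\mathbb Z_n$ in which $xy$ has colour $x+y$. The study of rainbow trees in this colouring goes back to the work of Graham and Sloane [8] on additive bases. They called a tree with $n$ edges *harmonious* if there is a surjection from its vertices to $\mathbb Z_n$ under which the edges have distinct sums. In 1980 they proposed the following additive counterpart of the graceful tree conjecture.

**Conjecture 1.1.** *Every tree is harmonious.*

Graham and Sloane proved this for caterpillars, and Fang [6] verified it for trees with at most 31 vertices. Gallian's survey [7] records many other special cases. Montgomery, Pokrovskiy and Sudakov [16] proved an asymptotic version, with $\mathbb Z_{n+o(n)}$ in place of $\mathbb Z_n$. Müyesser and Pokrovskiy [19] then proved the conjecture for large trees of bounded degree. They also formulated a stronger conjecture, a special case of one of Hovey [10], that every $n$-vertex tree has a rainbow copy in $K_{\mathbb Z_n}$. We prove this for large $n$, with no condition on the degrees.

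**Theorem 1.2.** *There is $n_0$ such that, for $n\ge n_0$, every $n$-vertex tree has a rainbow copy in $K_{\mathbb Z_n}$. In particular, every tree with at least $n_0$ edges is harmonious.*

For the second statement, delete a leaf from an $n$-edge tree and embed the rest. Then give the leaf the label which produces the one missing colour.

Large degrees change the nature of the problem. Suppose that all but 100 vertices are leaves attached to one vertex, which we may label $0$. Each of these leaves uses the same element of $\mathbb Z_n$ as a label and as a colour. So every edge sum among the other 100 vertices must be one of their 100 labels. Theorem 1.2 therefore contains an exact statement about every finite tree, however small.

### 1.1 The Chang–Hsu–Rogers conjecture on elegant trees

An $n$-vertex tree is *elegant* if it has a rainbow copy in $K_{\mathbb Z_n}$ which avoids the colour $0$. The conjecture of Chang, Hsu and Rogers [5], as stated in [19], is that every tree is elegant. It was proved in [19] for large trees of bounded degree.

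**Theorem 1.3.** *There are $n_0$ and $C$ such that every tree with $n\ge n_0$ vertices is elegant, except possibly when $n$ is even and two vertices have degree at least $n/2-C$.*

Balanced double stars show that some exception is needed (see also [7]). Let $4\mid n$ and take two adjacent vertices of degree $n/2$. Translate an elegant labelling so that they have labels $0$ and $a$. The missing colour is then even, and it equals $-(n/2-1)a$ by (2.1) below. So $a$ is even, and its order $m$ divides $n/2$. The leaves at $a$ take all or none of each non-trivial coset of $\langle a\rangle$, and at most $m-2$ elements of $\langle a\rangle$. Their number therefore cannot be $n/2-1$.

### 1.2 Proof methods

The flexible part of a tree may be far smaller than $n$, so we work mostly in an interval of integers. A theorem of Hall [9] lets us dispose of any set of leaves whose parents have small labels. The remaining vertices must then fill an interval exactly, and their colours must fill almost the same interval.

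When there are few non-leaves, we do this by explicit constructions. One of them uses the state of a juggling pattern (see [4]) to route three stars around the rest of the tree. When there are many non-leaves, we use the semi-random method and an interval analogue of the random Hall–Paige theorem of Müyesser and Pokrovskiy [18]. As in [12, 19], the labelling is completed on leaves or on paths of vertices of degree 2.

**Organisation.** Section 2 gives an overview and the tools we need. Sections 3 to 6 each treat one class of trees, and Section 7 shows that these classes cover all large trees. The matching theorem for intervals is proved in Appendix A.

## 2 Preliminaries and proof overview

### 2.1 Notation

Intervals consist of integers unless the context says otherwise. The *size* of an integer is its absolute value, and a set $X$ is *symmetric* if $X=-X$. Two multisets are *$m$-close* if their symmetric difference has at most $m$ elements.

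The *skeleton* of a tree is the subtree formed by its non-leaves. The neighbour of a leaf is its *parent*, and $\lambda(v)$ is the number of leaves with parent $v$. In a rooted tree we speak of *predecessors* and *children*.

Given a map $f$ on the vertices, the *colour* of an edge $uv$ is $f(u)+f(v)$. We call $f$ a *labelling* if it is injective and the colours are distinct. Labels are integers unless stated otherwise. For any tree $T$,

$$\sigma(T):=\sum_{v}(\deg_T v-1)f(v)=(\text{sum of the colours})-(\text{sum of the labels}).\tag{2.1}$$

Note that $\sigma(T)$ depends only on the labels of the skeleton. A labelling of an $n$-vertex tree by $\mathbb Z_n$ misses the colour $-\sigma(T)$, and adding $t$ to all labels adds $2t$ to this colour. So $T$ is elegant if it has a labelling by $\mathbb Z_n$ and either $n$ or $\sigma(T)+1$ is odd.

We write $\alpha\ll\beta$ if $\alpha$ is sufficiently small in terms of $\beta$. We write $\alpha\ll_{\rm poly}\beta$ if $\alpha\le\beta^K/K$ for a sufficiently large absolute constant $K$. The constants in $O(\cdot)$ are absolute unless a subscript shows otherwise. Roundings are omitted where they do not matter.

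### 2.2 Overview

Let $T$ have $k$ non-leaves. A leaf whose parent has label $a$ uses a label $y$ and the colour $y+a$. Once the skeleton is labelled, the task is thus to match the unused labels to unused colours with prescribed differences.

If almost all vertices are leaves at one or two parents, we label the rest so that every colour is also a label (Section 3). If three parents each have more leaves than a fixed power of $k$, then these leaves can be routed around a greedily labelled skeleton (Section 4).

In the remaining cases $k$ is large. If few vertices have many leaves, we remove their leaves with Hall's theorem. This creates a small defect, which the rest of the tree absorbs (Section 5). Otherwise there are many large stars of nearly equal size. We label their centres by multiples of a large integer $Q$, so that the defect is shared among $Q$ separate matching problems (Section 6).

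### 2.3 Removing leaves with Hall's theorem

**Theorem 2.1 (Hall [9]).** *If $a_1,\dots,a_N\in\mathbb Z_N$ have sum $0$, then $\mathbb Z_N$ can be enumerated as $y_1,\dots,y_N$ so that the elements $y_i+a_i$ are distinct.*

**Lemma 2.2.** *Let $T$ be an $n$-vertex tree and $F$ a set of $N-1$ leaves, so that $T-F$ has $M=n-N$ edges. Suppose that the parents of these leaves have labels $a_1,\dots,a_{N-1}\in[a^-,a^+]$, where $a^-<0<a^+$ and $a^+-a^-<M$. Then there is a set $Z_0$ of $M$ integers with*
$$[a^+,M+a^-]\subseteq Z_0\subseteq[1+a^-,M-1+a^+]$$
*such that the following hold, where $Y_j=[j,j+M]$ and $Z_j=Z_0+j$.*

1. *For each $j$, any labelling of $T-F$ which extends the given labels, and has label set $Y_j$ and colour set $Z_j$, extends to a labelling of $T$ by $\mathbb Z_n$.*
2. *If $N\ge a^+-a^-$, then $Z_0$ is a complete set of residues modulo $M$. Moreover, with $\beta=\lfloor\sum_i a_i/N\rfloor$,*
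$$|Z_0\cap(M,\infty)|-|Z_0\cap(-\infty,0]|=\beta,\qquad \sum Z_j-\sum Y_j=\beta M-j.$$

*Proof.* Apply Theorem 2.1 with $a_N=-\sum_{i<N}a_i$. Translate so that $y_N=0$, and represent the $y_i$ in $J=[1-N,0]$. Put $z_i=y_i+a_i$ for $i<N$, and let $z_N\in J$ represent $a_N$.

The $z_i$ are distinct modulo $N$ and lie in $[1-N+a^-,a^+-1]$. So they are distinct modulo $n$, and none is congruent to an element of $[a^+,M+a^-]$. We take $Z_0$ to represent the other $M$ residues modulo $n$. Giving the $i$th leaf the label $y_i+j$ proves (1).

If $N<a^+-a^-$, then $[1+a^-,M-1+a^+]$ has at least $n$ elements, so suitable representatives exist. Otherwise start from $[1,M]$. For each $z_i>0$ replace $z_i$ by $z_i+M$, and for each $z_i\le-N$ replace $z_i+n$ by $z_i+n-M$. This gives $Z_0$ and preserves the residues modulo $M$.

Let $\beta'$ be the number of replacements of the first kind minus the number of the second. Then $\beta'N=\sum z_i-\sum J=\sum_{i<N}a_i+z_N$. As $-N<z_N\le0$, we get $\beta'=\beta$, and (2) follows. ∎

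### 2.4 Zero-sum triples in an interval

Symmetric sets $X_1,X_2,X_3\subseteq[-L,L]$ are *$(\varepsilon,\ell)$-flexible* if they have the following property. Let $\bar X_1,\bar X_2,\bar X_3$ be multisets of equally many integers, with total sum $0$, such that each $\bar X_i$ is $\varepsilon L$-close to $X_i$ and all elements have size between $\ell$ and $1.9L$. Then they can be partitioned into triples $(x_1,x_2,x_3)$ with $x_i\in\bar X_i$ and $x_1+x_2+x_3=0$.

A *block* is a set $\{t:i\ell\le|t|<(i+1)\ell\}$. Random symmetric sets $X_1,X_2,X_3\subseteq[-L,L]$ are *$(p,\ell)$-random* if $\mathbb P(t\in X_i)=p$ for all $t$ and $i$, and their joint restrictions to different blocks are independent. Any dependence within a block is allowed.

**Theorem 2.3.** *Let $1/L\ll\varepsilon\ll_{\rm poly}p\le1/2$ and $1\le\ell\le L^{0.2}$. Then $(p,\ell)$-random sets are $(\varepsilon,\ell)$-flexible with high probability.*

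In an interval, different elements lie in different numbers of triples. The following weight corrects for this. Put $\omega(x,y)=\max(|x|,|y|,|x+y|)/L^2$ if $x,y,x+y\in[-L,L]$, and $\omega(x,y)=0$ otherwise. For $x=\alpha L\ge0$, the ranges $y<-x$, $-x\le y\le0$ and $y>0$ give

$$\sum_y\omega(x,y)=\frac{1-\alpha^2}2+\alpha^2+\frac{1-\alpha^2}2+o(1)=1+o(1).\tag{2.2}$$

By symmetry the same holds for $x<0$, and also when $x+y$ is fixed instead of $x$.

### 2.5 The nibble and McDiarmid's inequality

**Theorem 2.4 (Kahn [11]).** *Let $\eta\ll\zeta,1/K$. Give non-negative weights to the edges of a hypergraph whose edges have at most $K$ vertices. Suppose that the total weight at each vertex is at most $1$, and at each pair of vertices at most $\eta$. Then some matching has at least $(1-\zeta)w$ edges, where $w$ is the total weight.*

**Lemma 2.5 (McDiarmid [13]).** *If $Z$ is a function of independent variables, the $i$th of which affects it by at most $c_i$, then $\mathbb P(|Z-\mathbb EZ|\ge t)\le2\exp(-2t^2/\sum c_i^2)$.*

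## 3 Closed labellings

A labelling of a tree with root $\rho$ is *closed* if $f(\rho)=0$ and every colour is a label. Exactly one label is then not a colour, and we call it *open*.

Suppose that $T_0$ is obtained from an $n$-vertex tree $T$ by deleting the leaves at $\rho$. A closed labelling of $T_0$ within $n$ consecutive integers extends to a labelling of $T$ by $\mathbb Z_n$, since we can give the deleted leaves the unused residues.

### 3.1 One large star

Let $U$ be a tree with root $u$ and at least one edge. A *scheme* consists of a vertex $u^*\ne u$ and a bijection from $E(U)$ to $\{*\}\cup V(U)\setminus\{u,u^*\}$. A *$y$-solution* is a map $f:V(U)\to\mathbb Q$ under which each edge has as its colour the value at the corresponding vertex, where $*$ has value $y$.

**Lemma 3.1.** *Some scheme has a $y$-solution for every $y\in\mathbb Q$, and a $0$-solution whose values are distinct and non-zero.*

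*Proof.* We construct the $0$-solution, which determines the scheme. We often use the following *extension rule*. Let $\mu^-$ and $\mu^+$ be the least and greatest among $0$ and the labels given so far. If $x$ has a single labelled neighbour $w$, put
$$f(x)=\mu^--f(w)\ \text{ if }f(w)>0,\qquad f(x)=\mu^+-f(w)\ \text{ if }f(w)<0.$$
The new label is a new extreme, and the new colour is the old extreme. In Cases 1 and 2, each label after the first is defined by a linear equation from earlier ones. The same equations, with $y$ in place of $0$, give a $y$-solution.

*Case 1: at most one child of $u$ is a non-leaf.* Give the label $1$ to a grandchild of $u$, or to $u$ if it has none. Apply the rule, leaving $u$ and then its leaves until the end. Then $f(u)$ is the last positive label, so it is not a colour.

*Case 2: at least two children of $u$ are non-leaves, and some non-leaf has depth at least 2.* Let $p$ be a deepest non-leaf, and let $u'\ne p$ be the child of $u$ above it. Below another non-leaf child of $u$, take a deepest vertex $z$ of even depth, and let $w$ be its predecessor. All children of $p$ and $z$ are leaves.

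Give the predecessor of $w$ the label $1$. Apply the rule along the path up to $u$, then to $u'$, and then to $w$. Now $-f(w)>f(u)=\mu^+$. Give a leaf $x$ at $p$ the label $-f(w)$, which becomes the new maximum. Apply the rule to all remaining vertices except $p$, $z$ and their children. Then apply it to $p$, using its predecessor. Put
$$f(z)=f(p)-f(w),$$
so that $zw$ has colour $f(p)$ and $xp$ has colour $f(z)$.

If $f(p)>0$, then $f(z)$ is a new maximum. If $f(p)<0$, then $p$ has odd depth at least 3. Its predecessor was labelled after $x$, so has label greater than $-f(w)$. Hence $f(z)$ lies strictly between $f(p)$ and the previous minimum. In both cases $f(z)$ is new and has the same sign as $f(p)$. We finish by applying the rule to the remaining leaves of $p$ and $z$, which uses only the extreme of the opposite sign.

In the last two cases, all non-leaves other than $u$ are children of $u$. We list the vertices other than $u$ and start from the number $0$. Each label is the previous number minus the label of the vertex's predecessor, so the corresponding edge has the previous number as its colour.

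*Case 3: at least three children of $u$ are non-leaves.* Order the children as $c_1,\dots,c_m$, with $c_1,c_2,c_m$ non-leaves, and put $f(u)=2$. List a leaf of $c_1$, then $c_1,\dots,c_m$, then a leaf of $c_2$ and a leaf of $c_m$. Their labels are
$$1,\ -1,\ -3,\ \dots,\ 1-2m,\ 4-2m,\ 3.$$
The remaining leaves continue upwards. For a $y$-solution, take $f(c_1)=0$ and $f(u)=y$.

*Case 4: exactly two children $w,p$ are non-leaves, with $a\ge b$ leaves respectively.* Put $i=2\lfloor a/2\rfloor$ and begin as follows.

| | $f(u),f(p),f(w)$ | Start of the list | Labels |
|---|---|---|---|
| $a\ne1,3$ | $-i-1,\ 1-i,\ 2$ | $i$ leaves of $w$; $p$; $w$ | $-2,-4,\dots,-2i,\ 1-i,\ 2$ |
| $a=3$ | $-5,-2,3$ | 3 leaves of $w$; a leaf of $p$; $p$; $w$ | $-3,-6,-9,-7,-2,3$ |
| $a=1$ | $4,-2,-3$ | the leaf of $p$; $p$; the leaf of $w$; $w$ | $2,-2,1,-3$ |

Continue with the remaining leaves of $p$ and $u$, each of which gives a new extreme. If $a\ge5$ is odd, put the last leaf of $w$ at the very end. It steps down by 2 after a step up of at least 3, so its label is new.

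For a $y$-solution take $f(p)=0$. In the three rows, $(f(u),f(w))$ is then $\big(\frac{-y}{i-1},\frac y{i-1}\big)$, $\big(\frac{-y}2,\frac y2\big)$ and $\big(y,\frac{-y}2\big)$ respectively. ∎

**Corollary 3.2.** *Every rooted tree has a closed labelling.*

*Proof.* Put $f(\rho)=0$, and add the components of $T-\rho$ in turn. A single vertex takes any new label. Root a larger component at the neighbour $u$ of $\rho$, and take a $y$-solution, where $y$ is the current open label. Adding a large multiple of the $0$-solution makes its labels new and distinct. Since $\rho u$ has colour $f(u)$, the labelling remains closed. Finally, clear denominators. ∎

### 3.2 Two large stars

**Lemma 3.3.** *For every $m$ there is $C_1$ such that the following holds. Let $\rho\ne v$ be non-leaves of a tree $T$ with $\lambda(v)\ge C_1$, and suppose that all but at most $m$ vertices are leaves at $\rho$ or $v$. Let $T_0$ be $T$ without the leaves at $\rho$. Then $T_0$, rooted at $\rho$, has a closed labelling within $|T_0|+C_1$ consecutive integers.*

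*Proof.* Let $v=z_0,\dots,z_h=\rho$ be the path from $v$ to $\rho$. If it contains every non-leaf, we use the usual labelling of a caterpillar [8]. Starting from $\rho$, label one side of the bipartition $0,1,2,\dots$ and the other $-t,\dots,-1$, each in order along the caterpillar. The colours are consecutive and begin at $-t$, so this labelling is closed.

We may thus fix a non-leaf $x$ off the path, adjacent to some $z_i$. Put $f(\rho)=0$ and $f(v)=1$. Given an open label $y$, there are two ways to label a new neighbour of a labelled vertex $w$.

* **O1.** If $f(w)>0$, give it the label $y-f(w)$, which becomes open in place of $y$.
* **O2.** If $f(w)=-a\le0$, give it a very large label $X$, and give $a$ leaves of $v$ the labels $X-1,\dots,X-a$. The new colours are exactly the new labels.

If the open label is the least label, both operations are legal and keep it so. It therefore suffices to find a closed labelling of a subtree containing the path in which the open label is least. We can then label everything else, finishing with the remaining leaves of $v$. All choices before this last stage are bounded in terms of $m$.

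If $h=1$, there is nothing to do.

If $h\ge3$, treat $0$ as open and label $z_1,\dots,z_{h-2}$ by O1 and O2 alternately. Put $f(z_{h-1})=1-f(z_{h-2})$. The last two edges have colours $1$ and $f(z_{h-1})$, so the path has a closed labelling. If $h$ is odd, then $f(z_{h-1})=2+f(z_2)+f(z_4)+\dots+f(z_{h-3})$ is the greatest label, and we are done.

If $h\ge4$ is even, then $f(z_{h-1})$ is the only label below the open one. We find a vertex $w$ with $f(w)\ge2$ and an unlabelled neighbour as follows.

* If $f(z_i)\ge2$, take $w=z_i$.
* If $f(z_i)\le0$, label $x$ by O2 and take $w=x$.
* If $i=0$, let $x$ take the place of the leaf used in labelling $z_2$, and take $w=x$.

Now add leaves of $v$ by O1 until the open label is $f(z_{h-1})+1$. Applying O1 at $w$ makes the open label least.

Finally let $h=2$. If $z_1$ has degree 2, treat $0$ as open and label all vertices except $z_1$ by O1 and O2. Then label $z_1$ by O1, as a neighbour of $v$. The result is closed, with open label $1$.

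Otherwise put $f(z_1)=-1$, so that $1$ is open. If $i\ne0$, label $x$ by O2. If $i=0$, label a third neighbour of $z_1$ by O2, with $x$ in place of the leaf. In either case $f(x)$ is very large, so O1 at $x$ makes the open label least. ∎

## 4 Routing with three large stars

A *move* on a subset of $\mathbb Z_w$ replaces an element $i$ by $i+1$, provided that $i+1$ is not in the set.

**Lemma 4.1.** *Let $A,B\subseteq\mathbb Z_w$ with $0<|A|=|B|<w$. If $R\ge2w^2$ and $R\equiv\sum B-\sum A\pmod w$, then exactly $R$ moves can turn $A$ into $B$.*

*Proof.* List the integers with residues in $A$ and in $B$ as increasing sequences $(\alpha_i)$ and $(\beta_i)$. Shifting the indices of the second adds $w$ to $\sum_{i=1}^{|A|}(\beta_i-\alpha_i)$, so we may assume that this sum is $R$. The differences $\beta_i-\alpha_i$ vary by less than $2w$, so they are all non-negative.

If $\alpha_i<\beta_i$ and $\alpha_{i+1}=\alpha_i+1$, then $\alpha_{i+1}<\beta_{i+1}$. As $|A|<w$, some $\alpha_i<\beta_i$ can therefore be moved. We repeat this until the sequences agree. ∎

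**Proposition 4.2.** *A tree with $k$ non-leaves, three of which have at least $(10^4k)^7$ leaves each, is elegant.*

*Proof.* Let the three vertices be $v_1,v_2,v_3$, with $\lambda(v_1)\ge\lambda(v_2)\ge\lambda(v_3)$.

*Labelling the skeleton.* Put $f(v_1)=0$. Label the skeleton without $v_2,v_3$ greedily by multiples of 6 of size at most $6k$.

Choose $a\in[10^3k,10^3k+6]$, not divisible by 3, so that $a$ is even exactly when $\deg v_2$ is even and $\deg v_3$ is odd. Take $c\in\{1,3\}$ if these degrees have different parities, and $c\in\{2,4\}$ otherwise. Put
$$f(v_2)=a,\qquad f(v_3)=b=c-a,\qquad w=a-b.$$
Then $\sigma(T)$ is even and $\gcd(b,w)=1$. The two choices of $c$ give values of $\sigma(T)$ which differ by $2(\deg v_3-1)\in[w^7,0.7n]$. We choose $c$ so that $\sigma(T)$ is at distance at least $w^6$ from every multiple of $n$.

Put $\beta=\lfloor\sigma(T)/n\rfloor$. Since $v_2$ and $v_3$ have degree at most $n/2+k$, we have $|\beta|\le0.52a$. If $v_2v_3$ is not an edge, give one leaf of $v_1$ the label $c$. The colour $c$ is now used in either case.

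Reserve $R_1=w^3$ further leaves of $v_1$, and $R_2,R_3$ leaves of $v_2,v_3$ with $R_2+R_3=w^5$. Let $F$ consist of all other unlabelled leaves, and let $M=e(T-F)$. As $\sigma(T-F)=aR_2+bR_3+O(kw)$, we can choose $R_2$ so that $\sigma(T-F)=(\beta+\frac12)M\pm w$.

The parents of the leaves in $F$ then have total label $\sigma(T)-\sigma(T-F)$, which lies strictly between $\beta N$ and $(\beta+1)N$. So Lemma 2.2, with $[a^-,a^+]=[b,a]$, has the same value of $\beta$. Put $j=\beta M-\sigma(T-F)=-M/2\pm w$, so that
$$\sum Z_j-\sum Y_j=\sigma(T-F).\tag{4.1}$$

*Lanes.* Join each label $y\in\mathbb Z$ to the colours $y+a$ and $y+b$. This graph consists of $w$ infinite paths, which we call *lanes*. The label $y$ lies in lane $y$ and the colour $z$ in lane $z-b$, modulo $w$.

Call a label or colour *blocked* if it is used, or lies outside $Y_j$ or $Z_j$ respectively. The unblocked elements have a perfect matching if each maximal unblocked stretch of a lane lies between a blocked label and a blocked colour. We sweep from left to right, and call a lane *occupied* when its most recent blocked element is a colour.

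Just after the left end, the occupied lanes correspond to the blocked colours in $[j+b,j+a-1]$. By Lemma 2.2 there are $\nu=1-b+\beta\in[0.2w,0.8w]$ of them. Just before the right end, a lane must be occupied exactly when it has an unblocked colour in $[j+M+b+1,j+M+a]$. There are $\nu-1$ such lanes.

The elements already used are consecutive in each lane. Indeed, a small label $y$ can share its lane only with the colours $y+a$ and $y+b$. The labels $a,b$ share a lane with the colour $c$, which lies between them. Every other small colour has a lane to itself.

The used elements thus prescribe the states of at most $2k+2$ lanes just before them. Choose any set of $\nu$ occupied lanes consistent with this. One more label than colour has been used, so $\nu-1$ lanes are occupied just afterwards.

*Routing.* A leaf of $v_1$ with label $y$ blocks a label in lane $y$ and a colour in lane $y-b$. If the first lane is occupied and the second is not, this exchanges their states. As $\gcd(b,w)=1$, it is a move in the sense of Lemma 4.1 once the lanes are renumbered.

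Apply that lemma between the left end and the skeleton, and again between the skeleton and the right end. We can arrange that the total number $R_1'$ of moves lies in $(R_1-w,R_1]$. There is ample room to place successive moves between $2w$ and $3w$ apart.

The unblocked elements now have a perfect matching, with $R_2'$ differences $a$ and $R_3'$ differences $b$, say. Counting labels gives $\sum R_i'=\sum R_i$, and (4.1) gives $aR_2'+bR_3'=aR_2+bR_3$. Reducing modulo $w$ shows that $R_1'\equiv R_1$. Hence $R_i'=R_i$ for each $i$. We have labelled $T-F$, and Lemma 2.2 completes the proof. ∎

## 5 Trees with many small stars or long paths

Throughout this section, $1/M\ll\delta\ll_{\rm poly}p\le1/100$, and
$$L=\lfloor M/2\rfloor,\quad h=20\delta M,\quad\ell=M^{0.15},\quad\gamma=\sqrt\delta,\quad I=\{t:5h<|t|<L-20h\}.$$

### 5.1 Labelling most of the tree

Let $H$ be a forest with at most $M+1$ vertices. To *close* a set of vertices, repeatedly add any vertex with two neighbours in it. Each addition reduces the number of components of the set, so the set at most doubles. The *big* vertices are obtained by closing the set of vertices of degree at least $M^{0.9}$. There are at most $4M^{0.1}$ of them.

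**Lemma 5.1.** *Any set $W_0$ of at most $\delta M$ vertices lies in a set $W$ of at most $5\delta M$ vertices which contains the big vertices, such that each component of $H-W$ has at most $1/\delta$ vertices and each vertex outside $W$ has at most one neighbour in $W$. Moreover, $H[W]$ has a labelling by even integers in $[-h,h]$ with the following properties.*

1. *Big vertices have labels of size at most $8M^{0.1}$.*
2. *The labels of the other vertices, and the colours of their edges, have size greater than $\ell$.*
3. *The non-big vertices with labels in any interval of length $\ell$ have total degree at most $2M^{0.9}$.*

*Proof.* Some $\delta(M+1)$ vertices cut $H$ into components with at most $1/\delta$ vertices. Add these and the big vertices to $W_0$, and close the set.

Label the big vertices greedily. Then root the components of $H[W]$ and label the other vertices from the top down. Each has at most two labelled neighbours, so at most $3|W|$ values are excluded. We exclude $o(M)$ more values to ensure (2), and to keep the non-big vertices of degree at least $\sqrt M$ more than $\ell$ apart. This gives (3). ∎

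The next lemma labels everything except two reserved sets $G$ and $R$.

**Lemma 5.2.** *Let $r\in\{1,2\}$ and let $T_0$ be a tree with $M$ edges. Let $G$ be a set of at most $\gamma M$ vertices of degree at most 2, and let $W$ and its labelling be given by Lemma 5.1 for $T_0-G$.*

*Let $R$ be a set of $pM$ vertices of degree $r$ whose closed neighbourhoods are disjoint and avoid $W\cup G$. If $r=2$, suppose that their neighbours have degree 2 and have no neighbour in $W\cup G$. Suppose also that at least $pM$ vertices are neither in nor adjacent to $W\cup G\cup R$.*

*Then there are $(\delta^{1/3},\ell)$-flexible sets $X_1,X_2,X_3$, and an extension of the labelling to $T_0-G-R$, such that the following hold.*

* **A1.** *Every integer of size less than $\ell$ is used both as a label and as a colour. All other new labels and colours have size between $4h$ and $L-19h$.*
* **A2.** *For each $x\in R$ there is $a(x)\in I$ such that the neighbours of $x$ have labels $a(x)$ if $r=1$, and $a(x)\pm1$ if $r=2$. The set of the $a(x)$ is $O(\gamma M)$-close to $X_1$. The set of unused labels in $[-L,L]$ is $O(\gamma M)$-close to $X_2$.*
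* **A3.** *All but $O(\delta M)$ of the unused colours in $[-L,L]$ are partitioned into* units *contained in $I$. A unit is a set $\{c\}$ if $r=1$, and $\{c-1,c+1\}$ if $r=2$. The set of their centres $c$ is $O(\gamma M)$-close to $X_3$.*
* **A4.** *Take at most seven forms $\pm x+c$ or $\pm2x+c$ which map an interval $J$ into $[-L,L]$. For at least $p^9|J|-O(\delta M)$ choices of $x\in J$, all their values lie in $I$ and are unused both as labels and as colours. We may also insist that one form, or two forms which differ by a constant of size at least $\ell$, give centres of units.*

*Proof.* If $r=1$, delete $R$ and call its neighbours *anchors*. If $r=2$, contract each $x\in R$ with its two neighbours into one *anchor*. Delete $W\cup G$, and call the resulting forest $T'$.

We will give each vertex of $T'$ a *value*. This is its label, except that for $r=2$ an anchor with value $a$ stands for the labels $a-1$ and $a+1$, in a fixed order. So the colour of an edge of $T'$ is the sum of two values and a constant of size at most 2.

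An edge from $T'$ to $W$ is an *attachment*, and its end in $T'$ is *tied* if its other end is big. Divide $V(T')$ into four classes, according to whether a vertex is an anchor and whether it is tied.

*Random pools.* For each block choose $\xi\in[0,1]$ and $\theta\in\mathbb Z_4$ uniformly and independently. If $r=1$, call every integer *central*. If $r=2$, call $t$ central when $|t|-\theta\in\{0,1\}$ modulo 4.

Let $K$ be a large absolute constant. Working leftwards from 1, mark off in $[0,1]$ an interval of length $\delta$ for a *reservoir*. Then, taking the tied classes first, mark off for each class an interval of length $m/M+K\delta$, where $m$ is the number of labels it needs. The *pool* of a class consists of the integers whose block has $\xi$ in its interval. For anchors we keep only the central integers.

For the colours, keep the intervals of the reservoir and the tied classes. Next to them mark off an interval of length $m'/M+K\delta$, where $m'$ counts the edges of $T'$ and the attachments to non-big vertices. This interval defines the *colour pool*. Remove from all pools the integers within $8M^{0.1}$ of a multiple of $\ell$.

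The unmarked interval has length $p\pm O(\gamma)$ for labels and $rp\pm O(\gamma)$ for colours. Call the corresponding blocks *spare* for labels and for colours respectively. Define three subsets of $[-L,L]$.

* $X_1$ consists of the central integers with $\xi$ in a fixed subset, of measure $rp$, of the anchors' intervals.
* $X_2$ consists of the integers with $\xi\le p$.
* $X_3$ consists of the central integers with $\xi\le rp$.

These sets are $(p,\ell)$-random, so they are $(\delta^{1/3},\ell)$-flexible with high probability.

*Tied vertices.* For each tied class, cut $(8M^{0.1},\ell-8M^{0.1})$ into consecutive runs, one for each big vertex $w$, in increasing order of $f(w)$. If a proportion $\alpha$ of the class is adjacent to $w$, we can make its run have length at least $(1-o(1))\alpha\ell$.

We require the value of a neighbour of $w$ to lie in this run modulo $\ell$. By monotonicity, distinct values then give distinct colours to the attachments. Each such colour lies in the same block as its value, and hence outside the colour pool. We need not track these colours.

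*A fractional matching.* Set aside the $o(M)$ components of $T'$ with two or more tied vertices. Also set aside $4\ell$ components which each contain a vertex that is neither in nor adjacent to $W\cup G\cup R$ in $T_0$.

Restrict $\omega$ to pairs with $x,y,x+y\in I$. By (2.2), this is a weighted graph on $I$ with all degrees $1-O(\delta)$. For each remaining component $H$, run the stationary random walk on this graph along the edges of $H$. If $H$ has a tied vertex, condition on its value lying in its run. Let $\mu_H$ be the resulting distribution of values.

Each value of an untied vertex, and each tracked colour, equals a given integer with probability at most $(1+O(\delta))/M$. For a tied vertex this bound is divided by the density of its run. The conditioning affects the other bounds by only $o(1/M)$, because the runs have period $\ell$ and $\omega$ is piecewise linear.

Any two values or tracked colours are given by linearly independent forms in the values, apart from a value and the colour of its own attachment. With this exception, they equal a given pair of integers with probability $O_\delta(\ell/M^2)$.

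Call an assignment of values to $H$ *admissible* if its values and tracked colours lie in different blocks and in their pools. By Lemma 5.1(2), with $\mu_H$-probability $1-o(1)$ they lie in different blocks and avoid the removed integers. Every such assignment is admissible with the same probability $\pi_H=\Omega_\delta(1)$.

Form a hypergraph with one edge for each admissible assignment. The edge consists of $H$, the values and the tracked colours, and its weight is its $\mu_H$-probability divided by $\pi_H$. The expected weight at $H$ is $1-o(1)$. For an element of a pool, condition on the variables of its own block. The expected weight at that element is then at most $1-\delta$, by the choice of $K$.

Changing the variables of another block affects any of these weights by $O_\delta(M^{-0.1})$, where we use Lemma 5.1(3) for the attachments. These effects have sum $O_\delta(1)$. By Lemma 2.5, with high probability all the weights are within $o(1)$ of their expectations. Every pair has weight $O_\delta(M^{-0.1})$. After rescaling by $1-o(1)$, Theorem 2.4 labels all but $o(M)$ components.

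*The remaining components.* We label these one at a time, with all labels and colours in blocks of the reservoir. The exception is that each unused label or colour of size less than $\ell$ is prescribed in one of the $4\ell$ components set aside. It is placed at the vertex for which that component was chosen, or on an edge at that vertex.

Suppose that a component has $q$ free values. Its unprescribed labels and colours are distinct non-constant linear forms in them. So it has $\Omega_\delta(M^q)$ labellings in which these all lie in $I$. By Lemma 2.5 we may assume that $\Omega_\delta(M^q)$ of them lie in the reservoir. Each element used earlier excludes $O_\delta(M^{q-1})$ of these, and only $o(M)$ elements of the reservoir are ever used. So this stage succeeds, and A1 holds.

All but $O(\delta M)$ of the labels and colours outside spare blocks are now used, while the spare blocks are untouched within $I$. Take as units those which have a central centre and lie in $I$ within a block spare for colours. This gives A2 and A3.

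For A4, all the values lie in blocks with $\xi\le p/2$ with probability at least $(p/2)^7$. For all but $O(\ell)$ choices of $x$, the specified values are independently central with probability at least $1/4$. So A4 follows from Lemma 2.5 and a union bound. ∎

### 5.2 Finishing on leaves

**Proposition 5.3.** *Let $F$ be a set of leaves of a tree $T$, with at most $\delta M/4$ parents, such that $T_0=T-F$ has $M$ edges. If the leaves outside $F$ have at least $20pM$ parents, then $T$ is elegant.*

*Proof.* Put the parents of $F$ in $W_0$. If at most $\delta M/2$ vertices have even degree in $T$, add them to $W_0$. Otherwise choose such a vertex $v_0$ of degree at most $10/\delta$ which is neither big nor a parent of $F$, and add $v_0$ and its neighbours. Apply Lemma 5.1 to $T_0$, and then Lemma 2.2 with $a^\pm=\pm h$.

At least half of the non-leaves have at most two neighbours in the skeleton. So there is an independent set $U$ of $2pM$ such vertices, each of degree at most $1/p$, such that they and their leaves avoid $W$. Let $R$ consist of $pM$ leaves outside $W$, with distinct parents outside $W\cup U$. Apply Lemma 5.2 with $r=1$ and $G=\emptyset$.

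If $\sigma(T)$ is odd, then $v_0$ exists, and we change its label to an odd integer within 1 of $2h$. This is legal by A1, and it frees nothing of size less than $\ell$ by Lemma 5.1(2). So we may assume that $\sigma(T)$ is even.

Put $\Phi_j=\sum Z_j-\sum Y_j-\sigma(T_0)$. By (2.1), this is the sum of the unused colours in $Z_j$, minus the sum of the unused labels in $Y_j$, minus $\sum_{x\in R}a(x)$. As the $X_i$ are symmetric, $\Phi_{-L}=O(\gamma M^2)$. We reduce it by moving vertices of $U$.

Discard a vertex of $U$ if its label, or the colour of one of its skeleton edges, has size above $(1-p/10)L$. Discard it also if it or one of its leaves is incident with a label or colour of size less than $\ell$. Since labels and colours are distinct, at least $1.5pM$ vertices remain.

Take two of these which have not yet been moved and have the same degree $q+1$. Take any even $t$ with $|t|\le pL/50$. By A4, there is $x$ with $|x|\le pL/50$ such that adding $x$ and $t-x$ to their labels gives unused labels, and unused colours on their skeleton edges. Relabel their leaves one at a time, again using A4. This changes $\Phi_{-L}$ by $-qt$ and keeps $\sigma(T)$ even.

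After $O(\gamma M/p)$ such steps we have $|\Phi_{-L}|\le2/p$. Only $O(\gamma M/p^2)$ labels and colours change in total, so A4 always supplies a choice.

Put $j=-L+\Phi_{-L}$, so that $\Phi_j=0$. Apply flexibility to the $a(x)$, the unused labels and the negatives of the unused colours. The resulting triples label $R$, and Lemma 2.2 completes the proof. ∎

### 5.3 Finishing on paths

A vertex whose neighbours have labels $a\pm1$ behaves like a leaf whose colour is a unit. We use a few long paths to cover the colours which are not in units.

**Proposition 5.4.** *There is $\kappa>0$ such that, for large $k$, every tree with $k$ non-leaves and at most $\kappa k$ parents is elegant.*

*Proof.* Long paths are elegant, by the bounded degree theorem of [19] quoted in Section 1.1. So we may fix three leaves of the tree $T$. Let $F$ consist of the other leaves, and put $T_0=T-F$ and $M=k+2$. Take $p=1/100$ and $\kappa=\delta/10$.

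We have $\sum_v|\deg_{T_0}v-2|\le2\kappa k+6$. So, among the non-parents of degree 2, we can choose $\delta M/4$ disjoint paths with $3g$ edges each, where $g=\lceil1/\gamma\rceil$. Call these paths *gates*.

Let $G$ consist of the three leaves and the interiors of the gates. Let $W_0$ consist of the parents, the vertices of degree at least 3 and the ends of the gates. Apply Lemma 5.1 to $T_0-G$, and Lemma 2.2 with $a^\pm=\pm h$. All but $O(\gamma M)$ vertices are at distance at least 10 from $W\cup G$. So we can choose $R$ and apply Lemma 5.2 with $r=2$.

Put
$$c_j=2\sum Y_j-\sum Z_j+\sum_{v\in W}(\deg_{T_0}v-2)f(v).$$
Then $|c_{-L}|\le4hM$ and $c_{j+1}-c_j=M+2$. So there is $j$, of either parity, with $|j+L|\le5h$ and $|c_j|\le M+2$. In the final labelling, $\sigma(T)$ will be $\sum Z_j-\sum Y_j$ plus a known constant. We choose the parity of $j$ to make it even.

Using A4, give one of the three leaves a label within $L/10$ of $c_j/3$. Then label the other two so that the three labels have sum $c_j$. Within $Y_j$ and $Z_j$ we now have

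$$\sum(\text{unused colours})=2\sum(\text{unused labels})+2\sum_{x\in R}a(x)+\sum(\text{labels of ends of gates}).\tag{5.1}$$

Call an unused colour *loose* if it is not in an intact unit. There are $O(\delta M)$ loose colours, and the number of unused colours is $2|R|+3g\Gamma$, where $\Gamma$ is the number of gates. So we can break up units, half with odd and half with even centres, until exactly $g\Gamma$ colours are loose. Assign $g$ of them to each gate, including some of each parity.

Call a gate *even* if its assigned colours and its two end labels have even sum. Going through the gates in order, make each one even by exchanging, if necessary, one colour with the next gate. By (5.1), the last gate is then even too.

We label a gate three edges at a time. Suppose that the current end has label $u$, with $|u|\le L/10$, and that the next assigned colour is $z$. For the centre $c$ of a unit, continue with the labels
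$$c-1-u,\qquad z+u+1-c,\qquad 2c-u-z.$$
The three edges have colours $c-1$, $z$ and $c+1$. By A4 we can choose $c$ within $L/20$ of $(u+z)/2$ so that the unit and the labels are unused. The new end again has size at most $L/10$.

When two colours $z,z'$ remain, we take this step both from $u$ and from the far end $u'$. The two steps meet if their centres satisfy $c'-c=(u'+z'-u-z)/2$, which is an integer because the gate is even. By excluding $O(\ell)$ values of $u$ in the previous step, we ensure that $|c'-c|\ge\ell$ and that the five new labels are distinct forms in $c$. Then A4 applies again. The gates use only $O(\gamma M)$ labels and colours in total, so a choice is always available.

All the unused colours now lie in units. By (5.1), the sum of their centres is the sum of the unused labels and the $a(x)$. Flexibility labels $R$, and Lemma 2.2 completes the proof. ∎

## 6 Trees with many stars of similar size

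**Proposition 6.1.** *Let $1/k\ll\varepsilon\ll1$, and let $T$ be a tree with $k$ non-leaves. Suppose that $d\le\lambda(v)\le(1+\varepsilon)d$ for all $v$ in a set $A$, where $|A|\ge k/\log^2k$ and $|A|d\ge\varepsilon^{-10}k$. Then $T$ is elegant.*

*Proof.* Put $s=\varepsilon^2|A|/10$, and let $Q$ be the least even integer with $Q\ge k/(\varepsilon^5s)$. Then
$$\varepsilon^{-5}\le Q\le\log^3k,\qquad k/Q\le\varepsilon^5s,\qquad d\ge Q/\varepsilon^2.$$
Residues in this proof are modulo $Q$.

Choose a symmetric set $X\subseteq[-s,s]$ uniformly at random, and let $X'$ be its complement. By Theorem 2.3 and Lemma 2.5 we may assume the following.

* Both $(X,X,X)$ and $(X,X',X')$ are $(\varepsilon^{1/3},1)$-flexible.
* Every interval $J\subseteq[-s,s]$ contains $|J|/2+o(s)$ elements of $X$.
* Every integer of size at most $s$ is a difference of two elements of $X$ in at least $s/5$ ways.

Put $X^-=\{x\in X:|x|>\sqrt\varepsilon s\}$.

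*Step 1: choosing the stars.* Root the skeleton. At least $4s/\varepsilon^2$ non-root vertices of $A$ have depths of the same parity. Among them we can choose an independent set $S$ of $|X^-|-\varepsilon s$ vertices such that one of the following holds.

* **(I)** All vertices of $S$ have the same predecessor $w^*$.
* **(II)** No vertex is the predecessor of more than $\varepsilon^2s+1$ of them.

Indeed, if no $s$ candidates are siblings, take an $\varepsilon^2$ proportion, rounded up, of each family of siblings. Call the edges from $S$ to its predecessors *top edges*, and the vertices of $A\setminus S$ *helpers*. Fix $v^+,v^-\in S$ with at most $d$ neighbours in the skeleton.

*Step 2: choosing residues.* Give the vertices of $S$ the residue $0$, and the other non-leaves independent uniform residues. The residues of the colours of non-top skeleton edges are also independent and uniform. With positive probability, all the following hold.

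* Each residue occurs $(k-|S|)/Q\pm k^{0.6}$ times on non-leaves outside $S$, and similarly on non-top edges. It occurs on at least $|A|/(3Q)$ helpers.
* In case (I), the residue $r^*$ of $w^*$ is non-zero. In case (II), each residue occurs on at most $3\varepsilon^2s$ top edges.
* $\sigma(T)$ is even.

The first holds with high probability, and the last with probability at least $1/2$. For case (II), count ordered pairs of top edges with different predecessors and equal residues. Their expected number is at most $s^2/Q$, so with probability at least $1-\varepsilon$ there are at most $\varepsilon^4s^2$. Then, in each residue, all but $\varepsilon^2s$ top edges share a predecessor.

We now reserve some leaves of helpers and prescribe their residues. Take $|S|$ leaves *of the first kind*, whose colours are to have residue $0$. In case (I), also take $|S|$ leaves *of the second kind*, whose labels are to have residue $r^*$. Spread the residues of their parents evenly over all values except $0$ and, in case (I), $-r^*$.

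Call $0$, and in case (I) also $r^*$, *special*. Each special residue now occurs on $|S|+O(\varepsilon^2s)$ labels and on $|S|+O(\varepsilon^2s)$ colours. Every other residue occurs $O(\varepsilon^2s)$ times. The differences between the numbers of labels and colours in the various residues have total size $O(s)$.

While some residue $i$ has more colours than labels, take a residue $i'$ with more labels than colours. Reserve a leaf with residue $i$ at a helper with residue $i'-i$. There are enough such leaves, since $|A|d/(3Q)\ge s/\varepsilon^4$. At the end every residue is balanced, except that one residue $i_0$ has one extra label.

Let $F$ consist of the unreserved leaves whose parents are not in $S$, and let $M=e(T-F)$. By reserving fewer than $Q$ further leaves at helpers of residue $0$, we ensure that $Q\mid M$. Note that $M=(1\pm O(\sqrt\varepsilon))sd$ and $|F|\ge|A|d/3$.

*Step 3: labelling the skeleton.* Put $f(v^\pm)=\pm Q\lfloor1.5s\rfloor$, and label the rest of the skeleton from the top down.

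A vertex outside $S$ takes a label of size at most $\varepsilon Qs$ with its prescribed residue. There are about $2\varepsilon s$ options. In case (I) the top edges exclude at most $(1+o(1))\varepsilon s$ of them, since the relevant top colours lie in $f(w^*)+QX$. Everything else excludes $O(\varepsilon^2s)$ options.

A vertex of $S$ takes an unused label in $QX^-$. There are at least $\varepsilon s$ options, and $O(\varepsilon^2s)$ are excluded.

We may add $Q\tau$ to all labels outside $S$, for any $\tau=O(\varepsilon s)$. Indeed, the labels of $S$ and the colours at $S$ then have size at least $\sqrt\varepsilon Qs/2$, while all other labels and colours have size $O(\varepsilon Qs)$. We may also change each of $f(v^\pm)$ by a multiple of $Q$ of size at most $0.3Qs$.

Let $\beta$ be as in Lemma 2.2. As $X^-$ is symmetric, we initially have $\sigma(T-F)-\beta M=O(\varepsilon Qs^2d)$. Increasing $\tau$ by 1 increases $\beta$ by $Q$ or $Q-1$, and $\sigma(T-F)$ by $O(Qk)$. It therefore decreases $\sigma(T-F)-\beta M$ by $(1\pm0.1)Qsd$. Increasing one of $f(v^\pm)$ by $Q$ increases this quantity by between $Qd$ and $3Qd$. So we can arrange that
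$$j:=\beta M-\sigma(T-F)=-M/2\pm M/10\qquad\text{and}\qquad f(v^+)\ne-f(v^-).$$
Apply Lemma 2.2 with $a^\pm=\pm O(\varepsilon Qs)$. Then
$$\sum Z_j-\sum Y_j=\sigma(T-F).\tag{6.1}$$

Now label the reserved leaves greedily. Those of the first kind get colours in $QX^-$, and those of the second kind get labels in $f(w^*)+QX^-$. The others get labels in $[3Qs,4Qs]$ with their prescribed residues. Each time there are at least $\varepsilon s$ options, of which $O(\varepsilon^2s)$ are excluded.

Only the leaves at $S$ remain. The sets $Y_j$ and $Z_j$ have $M/Q$ elements of each residue, except that $Y_j$ has one more of residue $j$. By (2.1) we have $\sigma(T-F)\equiv-i_0$, so $j\equiv i_0$. Thus each residue has equally many unused labels and unused colours.

*Step 4: dividing into cells.* Identify each residue class with $\mathbb Z$ by translating and dividing by $Q$. A leaf at $v\in S$ then matches a label $y$ with the colour $y+f(v)/Q$ in the same class. Call $f(v)/Q$ its *difference*.

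In each class, cut $Y_j$ into intervals of length $(2\pm\varepsilon)s$. In a special class, centre one *special interval* at the point corresponding to $0$ or $f(w^*)$. An interval with centre $c$ gives two *cells*, $c+X$ and $c+X'$. In a special interval we omit $c+X$, which is almost entirely used both as labels and as colours. There are $t=(1\pm O(\sqrt\varepsilon))d$ cells.

For each $v\in S$, give every cell one leaf of $v$, except that $|\lambda(v)-t|$ cells get none or two. Choosing the exceptional cells cyclically, we make the differences in each cell $O(\sqrt\varepsilon s)$-close to $X$.

Next we use up the centre of each interval, both as a label and as a colour, if it is still unused. For an ordinary interval, use at most two leaves from its cell $c+X$. For a special interval, use leaves of $v^+$. This is possible because $f(v^+)$ is a colour only if $0$ is a label, and the labels $-f(v^+)$ and $f(w^*)-f(v^+)$ are unused.

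In any initial segment of a class, the numbers of unused labels and colours differ by $O(\sqrt\varepsilon s)$. So we can move $O(\sqrt\varepsilon s)$ elements across each boundary between intervals, and between the cells of each interval, to share out all unused labels and colours with equal numbers in every cell. Then move $O(\sqrt\varepsilon s)$ leaves into or out of each cell, so that it has as many leaves as labels.

The *error* of a cell is the sum of its colours minus the sums of its labels and differences. Each error is $O(\sqrt\varepsilon s^2)$, and the errors have sum $0$ by (6.1). Order the cells so that all partial sums of errors are $O(\sqrt\varepsilon s^2)$.

Exchanging two leaves between consecutive cells can transfer any amount of error of size at most $s$, by the third property of $X$. So $O(\sqrt\varepsilon s)$ exchanges at each cell make all the errors zero.

Finally, translate each cell so that its centre is $0$, and negate its colours. Flexibility labels its leaves, and Lemma 2.2 completes the proof. ∎

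## 7 Putting everything together

*Proof of Theorems 1.2 and 1.3.* Fix $\kappa$ and $\varepsilon$ as in Propositions 5.4 and 6.1, and take
$$1/n\ll1/k_0\ll1/D\ll\kappa,\varepsilon.$$
Let $T$ have $n$ vertices and $k$ non-leaves. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the numbers $\lambda(v)$, and choose $\rho$ with $\lambda(\rho)=\lambda_1$. By Proposition 4.2 we may assume that $\lambda_3<(10^4k)^7$.

Suppose first that $k<k_0$. Then $n-\lambda_1-\lambda_2\le m$ for some $m=m(k_0)$. Let $C_1$ be given by Lemma 3.3, and let $T_0$ be $T$ without the leaves at $\rho$.

If $\lambda_2<C_1$, then $T_0$ has boundedly many vertices. We double the labelling given by Corollary 3.2, and conclude that $T$ is elegant.

If $\lambda_2\ge C_1$, then $T_0$ has a closed labelling within $n-\lambda_1+C_1\le n$ consecutive integers. So $T$ has a rainbow copy in $K_{\mathbb Z_n}$, and it is elegant if $n$ is odd. If $\lambda_1\ge n/2+C_1$, we can double this labelling, so $T$ is again elegant. Otherwise $\lambda_1\ge\lambda_2\ge n/2-C_1-m$, which is the exception in Theorem 1.3.

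Now suppose that $k\ge k_0$. We show that $T$ is elegant. Set aside the two vertices with the most leaves. Divide the other parents into $O(\log k)$ classes by the conditions $d\le\lambda(v)<(1+\varepsilon)d$, where $d$ is a power of $1+\varepsilon$. By Proposition 6.1, we may assume that each class has at most $k/\log^2k+\varepsilon^{-10}k/d$ vertices.

Let $F$ consist of the leaves whose parents have more than $D$ leaves, and put $M=e(T-F)$. Summing over the classes gives a constant $K=K(\varepsilon)$ such that $F$ has at most $Kk/D$ parents, and
$$k-1\le M\le Kk\log D.$$
By Proposition 5.4 we may assume that $T$ has at least $\kappa k$ parents. So the leaves outside $F$ have at least $\kappa k/2$ parents. Put $p=\kappa/(40K\log D)$ and $\delta=5K/D$. As $D$ is large, we have $\delta\ll_{\rm poly}p$, and Proposition 5.3 applies. ∎

## References

[1] L. D. Andersen. Hamilton circuits with many colours in properly edge-coloured complete graphs. *Math. Scand.* 64 (1989).

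[2] B. Barber, D. Kühn, A. Lo, R. Montgomery and D. Osthus. Fractional clique decompositions of dense graphs and hypergraphs. *J. Combin. Theory Ser. B* 127 (2017).

[3] C. Bowtell, R. Montgomery, A. Müyesser and A. Pokrovskiy. A proof of Andersen's rainbow path conjecture for large $n$. arXiv:2608.06369.

[4] J. Buhler, D. Eisenbud, R. Graham and C. Wright. Juggling drops and descents. *Amer. Math. Monthly* 101 (1994).

[5] G. J. Chang, D. F. Hsu and D. G. Rogers. Additive variations on a graceful theme: some results on harmonious and other related graphs. *Congr. Numer.* 32 (1981).

[6] W. Fang. New computational result on harmonious trees. arXiv:1106.3490.

[7] J. A. Gallian. A dynamic survey of graph labeling. *Electron. J. Combin.*, DS6.

[8] R. L. Graham and N. J. A. Sloane. On additive bases and harmonious graphs. *SIAM J. Algebraic Discrete Methods* 1 (1980).

[9] M. Hall. A combinatorial problem on abelian groups. *Proc. Amer. Math. Soc.* 3 (1952).

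[10] M. Hovey. $A$-cordial graphs. *Discrete Math.* 93 (1991).

[11] J. Kahn. A linear programming perspective on the Frankl–Rödl–Pippenger theorem. *Random Structures Algorithms* 8 (1996).

[12] M. Krivelevich. Embedding spanning trees in random graphs. *SIAM J. Discrete Math.* 24 (2010).

[13] C. McDiarmid. On the method of bounded differences. *Surveys in Combinatorics* (1989).

[14] R. Montgomery. Spanning trees in random graphs. *Adv. Math.* 356 (2019).

[15] R. Montgomery. A proof of the Ryser–Brualdi–Stein conjecture for large even $n$. arXiv:2310.19779.

[16] R. Montgomery, A. Pokrovskiy and B. Sudakov. Embedding rainbow trees with applications to graph labelling and decomposition. *J. Eur. Math. Soc.* 22 (2020).

[17] R. Montgomery, A. Pokrovskiy and B. Sudakov. A proof of Ringel's conjecture. *Geom. Funct. Anal.* 31 (2021).

[18] A. Müyesser and A. Pokrovskiy. A random Hall–Paige conjecture. *Invent. Math.* 240 (2025).

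[19] A. Müyesser and A. Pokrovskiy. On the Graham–Sloane harmonious labelling conjecture. arXiv:2509.05280.

[20] N. Sauer and J. Spencer. Edge disjoint placement of graphs. *J. Combin. Theory Ser. B* 25 (1978).

## Appendix A: Proof of Theorem 2.3

The proof uses Montgomery's distributive absorption [14]. Absorbing pairs $\{t,-t\}$, and reducing a zero-sum set to such pairs, follows ideas from [18] and [15]. We correct the fractional matching by local adjustments, as in [2]. We need two known results.

**Lemma A.1 (Montgomery [14]).** *For large $N$ there is a bipartite graph of maximum degree at most $100$, with parts $U$ and $V\cup V'$, where $|U|=3N$ and $|V|=|V'|=2N$, which has a perfect matching after the deletion of any $N$ vertices of $V'$.*

**Lemma A.2 (Sauer–Spencer [20]).** *Two $m$-vertex graphs whose maximum degrees have product less than $m/2$ can be placed edge-disjointly on the same vertex set.*

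Call integers *separated* if they differ by at least $\ell$. If $c,c'$ are separated, then $x+c$ and $x+c'$ lie in different blocks for all but $O(\ell)$ values of $x$. So, by Lemma 2.5, the following holds with high probability.

* **B.** Let $c_1,\dots,c_m$ be pairwise separated, with $m\le101$. Let $J$ be an interval with each $J+c_j\subseteq[-L,L]$, and let $i_1,\dots,i_m\in\{1,2,3\}$. Then $p^m|J|\pm L^{0.9}$ integers $x\in J$ satisfy $x+c_j\in X_{i_j}$ for all $j$.

We show that B implies flexibility. Take $\bar X_1,\bar X_2,\bar X_3$ as in the definition, and say that the elements of $\bar X_i$ have *class* $i$. A *triple* consists of one element of each class, with sum zero.

Elements are removed as we cover them or set them aside. An element $t$ of class $i$ is *paired* if $t\in X_i$ and both $t$ and $-t$ remain in that class. Extra copies of a value are unpaired.

Initially $O(\varepsilon L)$ elements of $X_i$ or $\bar X_i$ are missing or unpaired, and Steps 1 and 2 remove $O(\varepsilon L)$ more. Every application of B in these steps has $|J|\ge L/1000$. So we can always choose new paired elements, and avoid $O(\ell)$ further values.

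**Switchers.** Let $t,t'\ge\ell$ be separated elements of one class, with $t+t'\le1.5L$. For an integer $x$, put
$$x'=x+t+t',\qquad y=-x-t,\qquad y'=-x-t'.$$
Suppose that $x,x'$ belong to a second class and $y,y'$ to the third. These four elements can be covered together with $\pm t$, using $(x,y,t)$ and $(x',y',-t)$. They can also be covered together with $\pm t'$, using $(x,y',t')$ and $(x',y,-t')$.

We call them a *switcher* if all four have size at least $L/100$. By B, there are always at least $p^4L/4$ switchers made of paired elements.

**Step 1: the absorber.** Put $N=\varepsilon L$ and $N'=\varepsilon^2L/100$. In each class, set aside a random *reservoir* of $N+N'$ pairs $\pm t$. By B and concentration, we may assume that any integer of size between $\ell$ and $L$ forms at least $\varepsilon^2L/4$ triples with elements of any two of the reservoirs.

For each class, take the graph in Lemma A.1 and delete $N-N'$ vertices of $V'$. Identify the rest of $V'$ with the reservoir, and $V$ with $2N$ further pairs of that class. We do this so that the neighbours of each $u\in U$ have separated positive elements. This is possible by Lemma A.2 for $V'$, and greedily for $V$.

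Suppose that $u\in U$ has neighbours $\pm t_1,\dots,\pm t_m$, with each $t_j>0$. By B, choose a paired element $a\in[-0.6L,-0.4L]$ of a second class so that each $b_j=-a-t_j$ is paired in the third class and the $|b_j|$ are separated. Set aside $\pm a$, all the $\pm b_j$, and a switcher for $|b_j|,|b_{j+1}|$ for each $j<m$.

For any $j$, these elements can be covered together with $\pm t_j$. We use the triples $\pm(a,b_j,t_j)$, and let the switchers cover the other pairs $\pm b_i$.

By Lemma A.1, everything set aside can be partitioned into triples once any $N'$ pairs are removed from each reservoir. In particular, the remaining elements have sum zero and are equally divided among the classes.

**Step 2: covering the unpaired elements.** Identify the three classes with the non-zero elements of $\mathbb F_2^2$. The unpaired elements have sum zero, and so do their classes. The following two operations preserve both facts.

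To *split* an unpaired element $t$, choose paired elements $x$ and $t-x$ in the other two classes and use the triple $(t,-x,x-t)$. This leaves $x$ and $t-x$ unpaired.

To *merge* unpaired elements $t_1,t_2,t_3$, let $s_0=0,s_1,s_2,s_3$ be their partial sums, and suppose that these are separated and have size at most $L/5$. Choose classes $c_0,\dots,c_3$ such that $c_{j-1}+c_j$ is the class of $t_j$. This is possible unless $t_1$ and $t_3$ share a class different from that of $t_2$, and in that case we first exchange $t_1$ and $t_2$. By B, choose $x$ with $|x|\le L/10$ so that each $x-s_j$ is paired in class $c_j$. Use the triples
$$(t_j,\ s_{j-1}-x,\ x-s_j),\qquad j=1,2,3.$$
Of the elements involved, only $x$ and $s_3-x$ remain unpaired.

We first split every unpaired element $t$, with $x$ within $L/1000$ of $t/2$. After ten such rounds, all unpaired elements have size at most $L/100$.

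Order them as $e_1,\dots,e_m$. Take a positive element next if one remains and the current sum is at most $L/50$, and otherwise take a negative one. Then all proper partial sums lie in $[\ell,L/20]$.

Split $e_1$, with $|x|\le L/10$. Then merge the two current elements with each of $e_2,\dots,e_{m-1}$ in turn. The separation needed in a merge holds if both current elements are separated from the next partial sum. We ensure this by excluding $O(\ell)$ values in the preceding choice.

Three unpaired elements remain. Their sum is zero and their classes have sum zero, so they form a triple.

**Step 3: covering almost all pairs.** The remaining elements form symmetric sets $B_i\subseteq X_i$ of equal cardinality, each missing $O(\varepsilon L)$ elements of $X_i$. Give each triple $(x,y,z)$ in them the weight $\omega(x,y)/p^2$.

By (2.2) and B, the total weight at each element is $1+O(\varepsilon/p^2)$. Write it as $\bar d+e(t)$, where $\bar d$ is the average. This average is the same in each class, and $e(t)=e(-t)$.

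Fix a class $i$ and put $H=B_i\cap[L/10,L/5]$. For each positive $t\in B_i$, and each $t'\in H$ separated from it, transfer weight $e(t)/|H|$ from $\pm t$ to $\pm t'$. We do this by dividing the amount equally among the switchers for $t,t'$. For each switcher, subtract its share from the two triples through $\pm t$ and add it to the two triples through $\pm t'$.

This does not affect the totals in the other classes. Since $\sum_{t>0}e(t)=0$, the total at every element of $B_i$ becomes $\bar d+o(1)$. Do this for all three classes.

Each share is $O(\varepsilon p^{-7}L^{-2})$, and a triple is involved in $O(L)$ shares. Every triple involved had initial weight at least $1/(100p^2L)$. So the weights remain non-negative and are $O(1/(p^2L))$.

Now regard each pair $\pm t$ as one vertex, and each triple together with its negative as one edge, with their average weight. After rescaling, Theorem 2.4 covers all but $o(L)$ pairs. The same number $\nu$ of pairs is left in each class.

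**Step 4: absorption.** Cover each remaining pair by a triple and its negative, using pairs from the other two reservoirs. This takes $2\nu$ pairs from each reservoir. Then choose triples and their negatives within the reservoirs until exactly $N'$ pairs of each have been used. Both stages can be done greedily, since $4N'<\varepsilon^2L/4$. Step 1 covers everything that is left. ∎
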